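\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem,tikz-cd,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\m}{\mathfrak m}\newcommand{\pp}{\mathfrak p}
\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathsf H}\newcommand{\KK}{\mathsf K}
\newcommand{\St}{\mathrm{St}}\newcommand{\ns}{\mathrm{ns}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
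\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\tr}{tr}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\title{Mordell--Weil groups of Eisenstein quotients in prime-power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq5$ and $N\neq p$ be primes. We determine the analytic rank of every weight-$2$ newform on $\Gamma_0(N^j)$ or $\Gamma_1(N)$ that is congruent to $E_2$ modulo $p$. It is one when the level is $N^2$ and $N\equiv1\bmod p$, and zero otherwise. The rank part of the Birch--Swinnerton-Dyer conjecture follows for the corresponding Eisenstein quotients. The main step is a descent on the non-split Cartan curve of level $N$, which determines the Eisenstein parts of its Mordell--Weil and Tate--Shafarevich groups. We also prove a rank one theorem for infinitely many levels $(N_1N_2)^2$.
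\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $p\geq5$ and $N\neq p$ be primes. Call a weight-$2$ newform $f$ \textit{Eisenstein} if $a_\ell(f)\equiv1+\ell$ modulo a fixed prime above $p$ for almost all primes $\ell$. Up to isogeny, the Eisenstein quotient of a modular Jacobian is the product of its factors $A_f$ with $f$ Eisenstein. Mazur proved that the Eisenstein quotient of $J_0(N)$ has finite Mordell--Weil group \cite{Mazur}. In level $N^2$, the Eisenstein newforms have recently been constructed and counted \cite{LW,LPW}, and their Hecke algebras have been identified with deformation rings \cite{LW2,LMP}. To our knowledge, the problem of determining their Mordell--Weil ranks has remained open. Our first theorem solves it.

\begin{theoremA}\label{thmA}
Let $f$ be an Eisenstein newform on $\Gamma_1(N)$, or on $\Gamma_0(N^j)$ for some $j\geq1$. Then one of the following holds:
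\begin{enumerate}
\item $f$ has level $N$, $N\equiv1\bmod p$, and $L(f,1)\neq0$;
\item $f$ has level $N^2$, $N\equiv-1\bmod p$, and $L(f,1)\neq0$;
\item $f$ has level $N^2$, $N\equiv1\bmod p$, and $L(f,s)$ has a simple zero at $s=1$.
\end{enumerate}
\end{theoremA}

By the theorems of Gross--Zagier, Kolyvagin--Logachev and Kato \cite{GZ,KL,Kato}, the group $A_f(\Q)$ is therefore finite in cases (i) and (ii), and has rank $\dim A_f$ in case (iii). So the rank part of the Birch--Swinnerton-Dyer conjecture holds for the Eisenstein quotients of $J_1(N)$ and of every $J_0(N^j)$.

Case (iii) is the main one. These forms occur in the Jacobian of the curve $X_{\ns}^+(N)$ attached to the normalizer of a non-split Cartan subgroup, and we deduce (iii) from a complete Eisenstein descent on that curve. Write $\m$ for the Eisenstein maximal ideal.

\begin{theoremA}\label{thmB}
Let $N\equiv1\bmod p$. Let $J$ be the Jacobian of $X_{\ns}^+(N)$, and let $Y$ be the complement of the cusps.
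\begin{enumerate}
\item The Hecke module $\Pic(Y)_\m$ is cyclic. A $\Q$-rational divisor generates it if and only if its degree is prime to $p$.
\item Modulo torsion, $\Pic(Y)_\m$ is free of rank one over the completion at $\m$ of the Hecke algebra of $J$.
\item We have $\Sha(J/\Q)[p^\infty]_\m=0$.
\end{enumerate}
\end{theoremA}

In particular, every rational point of $X_{\ns}^+(N)$, with or without complex multiplication, is a generator. We also express $J(\Q)_\m$ in terms of the Tate module; see Theorem \ref{thm:descent}.

By \cite{LPW}, case (iii) occurs exactly when $\Gamma_0(N)$ carries more than one Eisenstein newform, as it does for $(N,p)=(31,5)$ and $(181,5)$. With two primes in the level, we obtain explicit infinite families for every $p$.

\begin{theoremA}\label{thmC}
Let $N_1,N_2\equiv1\bmod p$ be distinct primes such that $N_1\equiv N_2\bmod4$ and $N_1$ is not a $p$-th power modulo $N_2$. There are at least $3(p-1)^2/4$ Eisenstein newforms on $\Gamma_0(N_1^2N_2^2)$, and all of them have analytic rank one.
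\end{theoremA}

Two observations underlie the rank one results. First, the cusps of $X_{\ns}^+(N)$ form a single Galois orbit of size divisible by $p$. As a result, the Kummer class of a divisor on the open curve remembers its degree modulo $p$. This is a relative of the odd-degree argument of Heegner and Birch \cite{Birch}. Second, the cohomology of the open curve modulo $\m$ is a quotient of the cohomology of $Y_0(N)$, which Mazur's theorems control. Nakayama's lemma then carries nonvanishing from the cusps to all Eisenstein newforms at once. The comparison with $Y_0(N)$ uses the projective modules of $\PGL_2(\F_N)$ and their relation to inertia at $N$, which Lang, Pollack and Wake introduced in this context \cite{LPW}. Lang, M\"uller and Palvannan \cite{LMP} use the same kind of reduction to level $\Gamma_0(N)$ for deformation rings. We prove the versions that we need.

Eisenstein descents beyond $J_0(N)$ were carried out by Kamienny for $J_1(N)$, at primes dividing generalized Bernoulli numbers \cite{Kam}, and by Gross and Lubin for $J_0(N^2)$ with $p=N$ \cite{GL}. Eisenstein criteria for the nontriviality of Heegner points on the curves $X_0(M)$ are due to Mazur, Gross, Ren, and Kriz--Li \cite{Mazur79,Gross,Ren,KrizLi}. For $X_{\ns}^+(N)$ of genus at least two, Dogra and Le Fourn show by analytic methods that at least two newforms have rank one \cite{DLF}; their method does not identify the forms. The converse theorems of \cite{CGLS,OAI} concern elliptic curves, and no form in (ii), (iii) or Theorem \ref{thmC} has rational coefficients (see Lemma \ref{lem:types}). Case (i) is a short deduction from Mazur's work and may be known to experts. We do not treat the leading term of the $L$-function, or forms of level $N^2$ with nontrivial Nebentypus.

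\subsection{Leitfaden}
Section \ref{sec:coh} sets up the cohomology of modular curves and recalls Mazur's results. Section \ref{sec:zero} treats the forms of rank zero. Section \ref{sec:cartan} develops the two observations above. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:descent}, and Theorem \ref{thmC} in Section \ref{sec:two}.

\subsection{Notation}
Fix embeddings of $\overline\Q$ into $\mathbb C$ and into each $\overline\Q_\ell$. Let $\OO$ be the ring of integers of a large enough finite extension of $\Q_p$, with maximal ideal $\pp$ and residue field $k$. Let $(\rho_f,V_f)$ be the $p$-adic Galois representation of a newform $f$. Thus $f$ is Eisenstein exactly when $\bar\rho_f$ has constituents $k$ and $k(1)$. Write $c\in G_\Q$ for complex conjugation. Its eigenspaces on a $\Z_p$-module $A$ are the \textit{even} part $A^+$ and the \textit{odd} part $A^-$. A bar over a curve denotes base change to $\overline\Q$.

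For a prime $N\ne p$, fix an element $\tau_N$ of the inertia group $I_N$ that topologically generates tame inertia. Let $\Delta_N$ be the largest $p$-group quotient of $\F_N^\times$.

The letter $M$ denotes a squarefree integer greater than $1$ and prime to $6p$. Put $\tilde G=\GL_2(\Z/M\Z)$ and $G=\PGL_2(\Z/M\Z)$. Let $B$, $U$ and $S$ be the upper triangular, upper unipotent and diagonal subgroups of $G$. For $H\subseteq G$, let $\tilde H$ be its preimage in $\tilde G$, and let $Y_H\subset X_H$ be the modular curves over $\Q$. The curve $Y(M)$ of full level is regarded over $\Q$, so $\tilde G$ acts on it.

Let $\mathcal H=\Z_p[T_\ell:\ell\nmid Mp]$ and $\m=(p,T_\ell-\ell-1:\ell\nmid Mp)$. For a Hecke module $A$ that is finitely generated over $\Z$ or $\Z_p$, we write $A_\m$ for the localization of its $p$-adic completion. This is a direct summand of the completion.

\section{Cohomology of modular curves}\label{sec:coh}

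This section lists the local types of Eisenstein newforms, introduces two functors on $\tilde G$-modules, and collects the facts that we need in level $\Gamma_0(N)$.

\subsection{Local types}
Let $f$ be a newform with trivial Nebentypus. Its \textit{type at $N$} is the representation of $\PGL_2(\F_N)$ on the vectors in its local component fixed by $1+NM_2(\Z_N)$. For a character $\chi$ of $\F_N^\times$, let $\pi(\chi)$ be induced from the character $\left(\begin{smallmatrix}a&*\\0&b\end{smallmatrix}\right)\mapsto\chi(a/b)$ of the Borel subgroup. Thus $\pi(1)=1\oplus\St$.

\begin{lemma}\label{lem:types}
Let $f$ be an Eisenstein newform with trivial Nebentypus. The eigenvalues of $\rho_f(\tau_N)$ are $\zeta^{\pm1}$ for a $p$-power root of unity $\zeta$, and one of the following holds.
\begin{enumerate}
\item $\zeta=1$, the level is not divisible by $N^2$, and the type is $\St$ or $1\oplus\St$.
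\item $\zeta\neq1$, $N\equiv1\bmod p$, $N^2$ exactly divides the level, and the type is $\pi(\chi)$ for the character $\chi$ of $\Delta_N$ with $\chi(\tau_N)=\zeta$.
\item $\zeta\neq1$, $N\equiv-1\bmod p$, $N^2$ exactly divides the level, and the type is cuspidal, attached to a character of $\F_{N^2}^\times$ of $p$-power order.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\rho_f(I_N)$ is pro-$p$, because its reduction is unipotent. So $\rho_f$ is tame at $N$, and $\rho_f(\tau_N)$ is conjugate to its $N$-th power. Its determinant is $1$. Its eigenvalues thus have the stated form, with $\zeta^N=\zeta^{\pm1}$. The remaining assertions follow from local-global compatibility \cite{Carayol}.
\end{proof}

\subsection{Cohomology with coefficients}
Let $\mathcal Y$ be the moduli stack of elliptic curves over $\Q$. A finitely generated $\Z_p[\tilde G]$-module $V$ defines a lisse sheaf on $\mathcal Y$. Set
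\[
\HH(V)=H^1(\overline{\mathcal Y},V(1)),\qquad \HH_c(V)=H^1_c(\overline{\mathcal Y},V).
\]
These groups carry commuting actions of $G_\Q$ and $\mathcal H$, functorially in $V$. The automorphism groups in $\mathcal Y$ have order prime to $p$, and its coarse space is the affine line. This gives the following standard properties.
\begin{enumerate}[label=(H\arabic*)]
\item The functor $\HH$ is right exact and $\HH_c$ is left exact. Both vanish on trivial modules.
\item If $pV=0$, then Poincar\'e duality and the Hochschild--Serre spectral sequence give
\[
\Hom(\HH(V),\F_p)=\HH_c(V^\vee)=\Hom_{\tilde G}\bigl(V,H^1_c(\overline Y(M),\F_p)\bigr).
\]
\item For a permutation module one recovers the cohomology of the corresponding modular curve $Y=X\setminus C$. We have $H^1(\overline Y,\Z_p(1))=H_1(X(\mathbb C),C;\Z_p)$. If $X$ is geometrically connected with Jacobian $J$, there is a residue sequence
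\[
0\to T_pJ\to H^1(\overline Y,\Z_p(1))\to\Z_p[C]^0\to0,
\]
where the last term consists of the divisors of degree zero on the geometric cusps.
\item The kernel of $\HH_c(V)\to H^1(\overline{\mathcal Y},V)$ is $V^U/V^{\SL_2}$ when $V$ is a $G$-module. Its elements are called \textit{boundary classes}. The group $G_\Q$ acts on $V^U$ through $S\cong(\Z/M\Z)^\times$ and the cyclotomic character.
\end{enumerate}

\begin{lemma}\label{lem:lifts}
Let $X$ be a smooth, proper, geometrically connected curve over a number field $L$. Let $C\subset X(L)$ be finite and nonempty, and put $Y=X\setminus C$. Let $\mathcal P$ be a torsor on $X$ under $A=\F_p$ or $\mu_p$. The $G_L$-set of lifts of its class to $H^1_c(\overline Y,A)$ is $(\prod_{x\in C}\mathcal P_x)/A$. In particular, an invariant lift exists if and only if all fibres $\mathcal P_x$ have the same class in $H^1(L,A)$.
\end{lemma}

\begin{proof}
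The group $H^1_c(\overline Y,A)$ classifies torsors on $\overline X$ with a trivialization along $C$. The automorphism group of a torsor on $\overline X$ is $A$.
\end{proof}

If $\mathcal P$ is obtained by taking a $p$-th root of a function whose divisor is divisible by $p$, then $\mathcal P_x$ is the Kummer class of the leading coefficient of that function at $x$.

\subsection{Level $\Gamma_0(N)$}
Put $T_0=(T_pJ_0(N))_\m$ and $\tilde T_0=H^1(\overline Y_0(N),\Z_p(1))_\m$. Let $\TT_0$ be the image of $\mathcal H$ in $\End(T_0)$. The path $\{0,\infty\}$ defines an element $e\in\tilde T_0^+$, and $e$ generates $\tilde T_0/T_0\cong\Z_p$.

\begin{theorem}[{\cite[II.9.7, II.14.1, II.16.3, II.18.10, III.1.2]{Mazur}}]\label{thm:mazur}
We have $T_0\neq0$ if and only if $N\equiv1\bmod p$. In that case the following hold.
\begin{enumerate}
\item The module $T_0$ is free of rank two over $\TT_0$.
\item For infinitely many $\ell$, the operator $\eta=T_\ell-\ell-1$ satisfies $\TT_0=\Z_p[\eta]$ and $T_0^+=\TT_0\,\eta e$.
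\item The torsion subgroup of $J_0(N)(\Q)$ is generated by $(0)-(\infty)$, and its order is the numerator of $(N-1)/12$.
\end{enumerate}
\end{theorem}

The calculation in the next proof is the one that determines the rational torsion of the generalized Jacobian; compare \cite{YY}.

\begin{proposition}\label{prop:levelN}
Let $N\equiv1\bmod p$.
\begin{enumerate}
\item We have $\tilde T_0^+=\Z_p[\eta]e$. In particular, $H^1(\overline Y_0(N),\mu_p)^+[\m]$ is a line.
\item The module $\mathsf E=\tilde T_0/\m\tilde T_0$ fits into a sequence $0\to\mu_p\to\mathsf E\to\F_p\to0$, and $\tau_N$ acts nontrivially on it.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from $\tilde T_0^+=\Z_pe+T_0^+$ and Theorem \ref{thm:mazur}(ii). The module $\tilde T_0^-=T_0^-$ is free of rank one over $\TT_0$, so $\mathsf E^+$ and $\mathsf E^-$ are lines. The kernel of the residue map $\mathsf E\to\F_p$ is an odd one-dimensional quotient of $T_0$, hence is $\mu_p$.

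It follows that $\Hom(\mathsf E,\mu_p)\subset H^1_c(\overline Y_0(N),\mu_p)$ is the full preimage of a line in $J_0(N)[p]$ with trivial Galois action. Let $\delta(z)=q\prod(1-q^n)^{24}$ and $g=\delta(z)/\delta(Nz)$. The divisor of $g$ is $(N-1)((0)-(\infty))$. By Theorem \ref{thm:mazur}(iii), our line is spanned by the torsor of $p$-th roots of $g$. The leading coefficient of $g$ is $1$ at $\infty$. It is $N^{12}$ at $0$, since $g\circ w_N=N^{12}/g$. By Lemma \ref{lem:lifts}, the lifts of this torsor form the Galois set of $p$-th roots of $N^{12}$, on which $\tau_N$ acts nontrivially.
\end{proof}

\section{Forms of analytic rank zero}\label{sec:zero}

Here we prove the first two cases of Theorem \ref{thmA}. Let $f$ be a newform and $Y$ the open modular curve on which it lives. Integration against $f$, divided by a period, gives a modular symbol $\phi_f\in H^1_c(\overline Y,\OO)^+$ with the eigenvalues of $f$. We scale it to be nonzero modulo $\pp$. Then $L(f,1)\neq0$ if and only if $\phi_f(\{0,\infty\})\neq0$.

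\subsection{Level $\Gamma_1(N)$}

\begin{proposition}\label{prop:gamma1}
If $f$ is an Eisenstein newform on $\Gamma_1(N)$, then $N\equiv1\bmod p$ and $L(f,1)\neq0$.
\end{proposition}

\begin{proof}
The Nebentypus is trivial modulo $\pp$, so it factors through $\Delta=\Delta_N$. If $N\not\equiv1\bmod p$ it is trivial, which contradicts Theorem \ref{thm:mazur}.

Let $Y'$ be the quotient of $Y_1(N)$ with group $\Delta$ over $Y_0(N)$, and put $A=H^1(\overline Y{}',\Z_p(1))^+_\m$. By right exactness of $\HH$, pushforward identifies the $\Delta$-coinvariants of $A$ with $\tilde T_0^+$. Proposition \ref{prop:levelN}(i) and Nakayama's lemma show that $\{0,\infty\}$ generates $A$ over $\mathcal H[\Delta]$. The symbol $\phi_f$ is a nonzero functional on $A$ and an eigenvector for $\mathcal H[\Delta]$. It cannot vanish on a generator.
\end{proof}

\subsection{The supercuspidal case}

\begin{proposition}\label{prop:minus}
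If $N\equiv-1\bmod p$ and $f$ is an Eisenstein newform on $\Gamma_0(N^2)$, then $L(f,1)\neq0$.
\end{proposition}

\begin{proof}
Take $M=N$. Let $R$ be the space of functions $\mathbb P^1(\F_N)\to k$ modulo constants, and let $\sigma\subset R$ consist of the functions with sum zero. The $N-1$ nontrivial characters of $U$ each occur once in $\sigma$, and $S$ permutes them simply transitively. Hence $\sigma$ is irreducible and $\sigma^S$ is a line. This line is spanned by the difference $h=\mathbf1_0-\mathbf1_\infty$ of two characteristic functions. The Brauer character of $\sigma$ is $\St-1$. So $\sigma$ is self-dual, and by the character table it is the reduction of each type in Lemma \ref{lem:types}(iii).

By (H1) we have $\HH_c(\sigma)\subseteq\HH_c(R)$, and there is an exact sequence
\[
0\to H^1_c(\overline Y_0(N),k)\to\HH_c(R)\to H^2_c(\overline{\mathcal Y},k)=k(-1).
\]
The last term is odd. After localization at $\m$ the first term is a line, by Theorem \ref{thm:mazur}. Using (H2), we obtain
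\begin{equation}\label{eq:multone}
\dim_k\Hom_{\tilde G}\bigl(\sigma,H^1_c(\overline Y(N),k)^+_\m\bigr)\leq1.
\end{equation}

A cusp of $\overline Y(N)$ determines a point of $\mathbb P^1(\F_N)$, namely the image under the level structure of the subgroup $\mu_N$ of the Tate curve. This point is unchanged by $G_\Q$ and by isogenies of degree prime to $N$. Pulling back functions to the cusps and taking boundary classes therefore defines an element $\partial$ of the space in \eqref{eq:multone}.

The map $z\mapsto z/N$ identifies $Y_S$ with $Y_0(N^2)$ and preserves $\{0,\infty\}$. The two ends of this path determine the two coordinate lines. Thus $(\partial h)(\{0,\infty\})=\pm2$.

The pullback of $\phi_f$ to $Y(N)$ generates a lattice in the type of $f$. Its reduction is nonzero, since pullback is injective on $H^1_c$. So the reduction is the image of a vector of $\sigma^S$ under a nonzero element of the space in \eqref{eq:multone}. It is therefore a nonzero multiple of $\partial h$, and $\phi_f(\{0,\infty\})$ is a unit.
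\end{proof}

\section{Non-split Cartan curves}\label{sec:cartan}

From now on, every prime factor of $M$ is congruent to $1$ modulo $p$. Let $D=\prod_{N\mid M}D_N$, where $D_N\subset\PGL_2(\F_N)$ is the normalizer of a non-split torus. The order $2(N+1)$ of $D_N$ is prime to $p$. Write $X=X_D$ and $Y=Y_D$, with cusps $C$ and Jacobian $J$, and put
\[
T=(T_pJ)_\m,\qquad\tilde T=H^1(\overline Y,\Z_p(1))_\m,\qquad\Delta=\prod_{N\mid M}\Delta_N.
\]

\subsection{The reduction step}
First take $M=N$ prime. As $p\nmid N+1$, we have $\F_p[G/B]=1\oplus\St$, and the reduction of $\St$ is absolutely irreducible; we keep the same symbol for it. Let $P_N$ be the projective cover of the trivial module over $\Z_p[G]$. The next lemma is a piece of the block theory used in \cite{LPW}.

\begin{lemma}\label{lem:block}
\begin{enumerate}
\item There is a central element $\varpi_N\in\Z_p[G]$ that acts on $\pi(\chi)$ by $\chi(\tau_N)+\chi(\tau_N)^{-1}-2$ for every character $\chi$ of $\Delta_N$.
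\item The module $W_N=P_N/(p,\varpi_N)P_N$ fits into an exact sequence $0\to\St\to W_N\to1\to0$.
\item We have $\Z_p[G/D]=P_N\oplus P'$, where $P'\otimes\overline\Q_p$ has no constituent in common with any of these $\pi(\chi)$. Moreover $\dim\pi(\chi)^D=1$ and $\St^D=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d\in\F_N^\times$ be the $p$-primary part of the image of $\tau_N$. Let $K$ be the sum of the $N(N+1)$ conjugates of $\mathrm{diag}(d,1)$. For $\chi\neq1$, the element $N^{-1}K-2$ acts on $\pi(\chi)$ by $\chi(d)+\chi(d)^{-1}-2$. It acts on $1$ by $N-1$ and on $\St$ by $(1-N)/N$. The central idempotents $e_1$ and $e_\St$ become $p$-integral after multiplication by $N-1$. We can therefore take
\[
\varpi_N=N^{-1}K-2-(N-1)e_1+N^{-1}(N-1)e_\St.
\]

The module $I=\Ind_B^G\Z_p[\Delta_N]$ is induced from a subgroup of order prime to $p$, so it is projective. It surjects onto $1\oplus\St$. It thus has $P_N\oplus P_\St$ as a summand, where $P_\St$ is the projective cover of $\St$. By (i), $\varpi_N$ acts on $I$ as $[d]^{-1}([d]-1)^2$. So $\varpi_N$ is nilpotent on $I/pI$, and $I/(p,\varpi_N)I$ has constituents $1,1,\St,\St$.

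By Brauer reciprocity, both $P_N$ and $P_\St$ contain every $\pi(\chi)$ with $\chi\neq1$ in characteristic zero. Hence $\Hom_G(P,\tilde P)\neq0$ for all $P,\tilde P\in\{P_N,P_\St\}$. By Nakayama's lemma, these four modules remain nonzero modulo $(p,\varpi_N)$. This says that both $1$ and $\St$ occur in each of $P_N/(p,\varpi_N)$ and $P_\St/(p,\varpi_N)$. There is room for only one copy of each, which proves (ii).

Finally, $\Z_p[G/D]$ is projective and surjects onto $1$, so $P_N$ is a summand. Since $D$ is transitive on $\mathbb P^1(\F_N)$, we have $\dim\pi(\chi)^D\leq1$ for all $\chi$. The summand $P_N$ already accounts for this multiplicity, which gives (iii).
\end{proof}

For general $M$, put $W=\bigotimes_{N\mid M}W_N$.

\begin{proposition}\label{prop:reduction}
\begin{enumerate}
\item The representation $T\otimes\overline\Q_p$ contains $V_f$ exactly once for each Eisenstein newform $f$ on $\Gamma_0(M'^2)$ with $M'\mid M$, and it has no other constituents.
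\item We have $\tilde T/\m\tilde T=\HH(W)/\m\HH(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Lemmas \ref{lem:types} and \ref{lem:block}(iii). It is also a case of Chen's isogeny \cite{Chen}.

For (ii), consider the eigensystems in $\HH(\Z_p[G])_\m\otimes\overline\Q_p$. The cuspidal ones are described by Lemma \ref{lem:types}. The others occur in the divisors on the cusps, that is, in $\overline\Q_p[G/U]$. This is a sum of representations $\bigotimes_N\pi(\chi_N)$ indexed by the characters $\chi$ modulo $M$. The associated Galois representation is $\chi^{\pm1}\oplus\chi^{\mp1}(1)$, and it survives localization only if $\chi$ has $p$-power order.

Thus, for every eigensystem and every $N\mid M$, there is a character $\chi$ of $\Delta_N$ such that $\PGL_2(\F_N)$ acts through constituents of $\pi(\chi)$ and $\tau_N$ has trace $\chi(\tau_N)+\chi(\tau_N)^{-1}$. Since $\tilde T$ is torsion free, Lemma \ref{lem:block}(iii) gives $\tilde T=\HH(\bigotimes P_N)_\m$.

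Let $\TT$ be the image of $\mathcal H$ in $\End(\tilde T)$. It embeds as a closed subring in a product of copies of $\OO$, one for each eigensystem. By the Chebotarev density theorem, $\TT$ contains the tuple $t(g)$ of traces of any $g\in G_\Q$. By Lemma \ref{lem:block}(i), $\varpi_N$ acts on $\tilde T$ as $t(\tau_N)-2$, which lies in the maximal ideal $\m\TT$. Part (ii) now follows from the right exactness of $\HH$.
\end{proof}

\subsection{The Kummer map and the degree}
The set of cusps is $D\backslash G/U$. For each $N\mid M$ its factor has $(N-1)/2$ elements. The torus $S$ is transitive on it because $G=DB$. Therefore $G_\Q$ acts on $C$ through a simply transitive action of $\Gamma=\prod_{N\mid M}\F_N^\times/\{\pm1\}$.

So $\Z_p[C]^0$ is isomorphic to the augmentation ideal of $\Z_p[\Gamma]$. Its module of Galois coinvariants is $\Delta$, with $gx-x$ mapping to the class of $g$. The operator $T_\ell$ commutes with $\Gamma$, so it acts as an element of $\Z_p[\Gamma]$ of degree $1+\ell$. It thus acts on $\Delta$ by $1+\ell$. The residue map now gives a $G_\Q$-invariant surjection
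\[
\lambda\colon\tilde T\to\Delta.
\]

Since $Y$ is affine, $\Pic(\overline Y)$ is divisible. The $p^n$-th roots on $\overline Y$ of a line bundle on $Y$ form a torsor under $H^1(\overline Y,\mu_{p^n})$. Passing to the limit and localizing gives a map
\[
\kappa\colon\Pic(Y)_\m\to H^1(\Q,\tilde T).
\]
The construction commutes with pullbacks and norms, so $\kappa$ is Hecke equivariant. On $\Pic^0(X)$ it is induced by the usual Kummer map of $J$.

\begin{lemma}\label{lem:degree}
Let $Z$ be a $\Q$-rational divisor on $X$. Up to sign, $\lambda_*\kappa(Z)\in\Hom(G_\Q,\Delta)$ is $\deg Z$ times the cyclotomic surjection $G_\Q\to\Delta$.
\end{lemma}

\begin{proof}
A $p^n$-th root on $\overline Y$ is given by an equation $Z=p^nZ'+x+\operatorname{div}(h)$ on $\overline X$, with $x$ supported on $C$. The root determines $x$ modulo $p^n$, and $\deg x\equiv\deg Z\bmod p^n$. Up to sign, the residue of the Kummer cocycle is $g\mapsto gx-x$. The image of $gx-x$ in $\Delta$ is $\deg x$ times the class of $g$.
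\end{proof}

\subsection{Heegner divisors}
Let $E$ be an imaginary quadratic field in which all primes dividing $M$ are inert. Write $h_E$ for its class number, $H_E$ for its Hilbert class field, and $\chi_E$ for its character. The Galois action on the $M$-torsion of an elliptic curve over $H_E$ with multiplication by $\OO_E$ factors through the non-split Cartan group $(\OO_E/M)^\times$. This gives a point $x\in Y(H_E)$. Its trace to $\Q$ is a rational divisor $Z_E$ of degree $2h_E$.

\begin{lemma}\label{lem:field}
If the primes dividing $M$ are congruent to each other modulo $4$, then $E$ can be chosen with $p\nmid h_E$.
\end{lemma}

\begin{proof}
If they are $3$ modulo $4$, take $E=\Q(i)$. Otherwise we use a theorem of Wiles \cite{Wiles}, restated in \cite[\S1]{Beckwith}. It provides an imaginary quadratic field with class number prime to $p$ in which any given finite set of odd primes other than $p$ is inert, as long as none of them is both $1$ modulo $p$ and $3$ modulo $4$.
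\end{proof}

Since $C$ is a single closed point, we have $\Pic(Y)\otimes\Q=J(\Q)\otimes\Q$. So we may speak of the $f$-component of a divisor in $\Pic(Y)\otimes\overline\Q_p$.

\begin{proposition}\label{prop:GZ}
Let $f$ be an Eisenstein newform on $\Gamma_0(M^2)$. If the $f$-component of $Z_E$ is nonzero, then $L(f,s)$ has a simple zero at $s=1$, and $L(f\otimes\chi_E,1)\neq0$.
\end{proposition}

\begin{proof}
At each $N\mid M$, the form $f$ is a principal series whose root number is $\chi(-1)=1$. The archimedean root number is $-1$, so $L(f,1)=0$.

We use the following consequence of the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}. Suppose that a map from a modular curve to $A_f$ sends the Hodge class to torsion, and that the image of a point with multiplication by $E$ has a trace to $E$ of infinite order. Then $L(f,s)L(f\otimes\chi_E,s)$ has nonzero derivative at $s=1$.

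The Hodge class of $X$ is a rational multiple of $C$. Apply the above to the map $y\mapsto(\deg C)y-C$ followed by a projection $J\to A_f$. The trace to $\Q$ of the image of $x$ has infinite order by hypothesis, so its trace to $E$ does too. Hence $L'(f,1)L(f\otimes\chi_E,1)\neq0$.
\end{proof}

\section{The descent in prime level}\label{sec:descent}

In this section $M=N$ is prime and $\tau=\tau_N$. We embed the Selmer group in the cohomology of a group with two generators, and then show that the rational points fill this larger group.

\subsection{A comparison lemma}
Let $F=\Z/2\Z*\Z$, mapped to $G_\Q$ by sending its generators to $c$ and $\tau$. Let $A$ be a $\Z_p[G_\Q]$-module. Every class in $H^1(F,A)$ contains a cocycle vanishing at $c$, unique up to the coboundary of an element of $A^+$. Its value at $\tau$ is arbitrary. Therefore
\[
Q(A):=H^1(F,A)=A/(\tau-1)A^+,
\]
and $Q$ is right exact.

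\begin{lemma}\label{lem:flat}
Let $\mathcal A$ be a commutative finite flat group scheme over $\Z[1/N]$ whose generic fibre $A$ has all constituents equal to $\F_p$ or $\mu_p$. The map $H^i_{\mathrm{fppf}}(\Z[1/N],\mathcal A)\to H^i(F,A)$ is bijective for $i=0$ and injective for $i=1$. Consequently $\Sel_{p^n}(J)_\m$ injects into $Q(T)/p^n$.
\end{lemma}

\begin{proof}
Taking schematic closures, we filter $\mathcal A$ by group schemes of order $p$. As $p>2$, these are $\Z/p\Z$ or $\mu_p$ \cite[I.1]{Mazur}. By the five lemma it suffices to treat these two cases, in which the claim for $i=0$ is clear. For $\Z/p\Z$, the first cohomology is $\Hom(\Delta,\Z/p\Z)$, and $\tau$ generates $\Delta$. For $\mu_p$, it is generated by the Kummer class of $N$, which is nontrivial on $\tau$.

Now $J$ extends to an abelian scheme $\mathcal J$ over $\Z[1/N]$. Selmer classes are flat at every prime other than $N$, so they come from $H^1_{\mathrm{fppf}}(\Z[1/N],\mathcal J[p^n])$; see \cite{Ces}. Apply the first assertion to $\mathcal J[p^n]_\m$, whose generic fibre is $T/p^nT$.
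\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}
Let $\kappa_F\colon\Pic(Y)_\m\to Q(\tilde T)$ be $\kappa$ followed by restriction to $F$.

\begin{proposition}\label{prop:cyclic}
For a rational divisor $Z$, the element $\kappa_F(Z)$ generates the Hecke module $Q(\tilde T)$ if and only if $p\nmid\deg Z$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:block}(ii) and (H1), the group $H^1(\overline Y_0(N),\mu_p)=\HH(\St)$ surjects onto $\HH(W)$. By Proposition \ref{prop:reduction}(ii), the module $\mathsf E$ therefore surjects onto $\tilde T/\m\tilde T$. Applying $Q$ gives surjections
\[
Q(\mathsf E)\twoheadrightarrow Q(\tilde T)/\m Q(\tilde T)\overset{\lambda}{\twoheadrightarrow}\Delta/p\Delta.
\]
By Proposition \ref{prop:levelN}(ii) we have $(\tau-1)\mathsf E^+=\mu_p$, so $Q(\mathsf E)$ has order $p$. Hence both maps are isomorphisms. By Lemma \ref{lem:degree}, the image of $\kappa_F(Z)$ in $\Delta/p\Delta$ is nonzero exactly when $p\nmid\deg Z$. Nakayama's lemma finishes the proof.
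\end{proof}

The following is Theorem \ref{thmB}, together with the description of the Mordell--Weil group.

\begin{theorem}\label{thm:descent}
We have $\Sha(J/\Q)[p^\infty]_\m=0$, and the Kummer maps induce isomorphisms
\[
J(\Q)_\m\cong T/(\tau-1)T^+,\qquad\Pic(Y)_\m\cong\tilde T/(\tau-1)\tilde T^+.
\]
The module $\Pic(Y)_\m$ is cyclic, and a rational divisor generates it if and only if its degree is prime to $p$. Modulo torsion, it is free of rank one over the image of $\mathcal H$ in $\End(T)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:field}, the curve $X$ has a rational divisor of degree prime to $p$. Hence $\Pic^0(X)\otimes\Z_p=J(\Q)\otimes\Z_p$, and $\kappa_F$ is surjective by Proposition \ref{prop:cyclic}. Consider the diagram
\[
\begin{tikzcd}
0\ar[r]&J(\Q)_\m\ar[r]\ar[d]&\Pic(Y)_\m\ar[r,"\deg"]\ar[d,"\kappa_F"]&\Z_p/(N-1)\ar[r]\ar[d]&0\\
0\ar[r]&Q(T)\ar[r]&Q(\tilde T)\ar[r,"\lambda"]&\Delta\ar[r]&0.
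\end{tikzcd}
\]
The top row is exact because $\Pic(Y)=\Pic(X)/\Z C$ and $\deg C=(N-1)/2$. The bottom row is the $F$-cohomology of the residue sequence. Indeed, $c$ acts trivially on $C$ and $\tau$ generates $\Gamma$, so $H^0(F,\Z_p[C]^0)=0$ and $Q(\Z_p[C]^0)=\Delta$.

By Lemma \ref{lem:degree}, the right vertical map sends $1$ to the class of $\tau^{\pm1}$, so it is bijective. It follows that the left vertical map is surjective. For every $n$, Lemma \ref{lem:flat} now gives injections
\[
J(\Q)_\m/p^n\hookrightarrow\Sel_{p^n}(J)_\m\hookrightarrow Q(T)/p^n
\]
whose composite is surjective. Both are therefore bijective. This proves that $\Sha(J/\Q)[p^n]_\m=0$, and that the left vertical map is an isomorphism. Hence so is $\kappa_F$. The statement about generators is then Proposition \ref{prop:cyclic}.

By Proposition \ref{prop:reduction}(i), we have $\Pic(Y)_\m\otimes\overline\Q_p=\bigoplus_fQ(V_f)$, with $f$ running over the Eisenstein newforms on $\Gamma_0(N^2)$. By Lemma \ref{lem:types}, $\tau-1$ is invertible on $V_f$, so each $Q(V_f)$ is a line. The torsion-free quotient of $\Pic(Y)_\m$ is thus a cyclic module with the same annihilator as $T$.
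\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $f$ has level $N$, apply Proposition \ref{prop:gamma1}. Otherwise Lemma \ref{lem:types} shows that the level is $N^2$ and that $N\equiv\pm1\bmod p$. Proposition \ref{prop:minus} handles $N\equiv-1\bmod p$. If $N\equiv1\bmod p$, choose $E$ as in Lemma \ref{lem:field}. By Theorem \ref{thm:descent}, the divisor $Z_E$ generates $\Pic(Y)_\m$, so its $f$-component is nonzero. Now apply Proposition \ref{prop:GZ}.
\end{proof}

\section{Levels with two prime factors}\label{sec:two}

Let $M=N_1N_2$, where $N_1$ is not a $p$-th power modulo $N_2$. We abbreviate the subscript $N_i$ to $i$, and fix surjections $\log_i\colon\F_{N_i}^\times\to\F_p$. Thus $\log_2N_1\neq0$. In place of Proposition \ref{prop:cyclic}, we determine all maps from $\HH(W)$ to $\F_p$ and to $\mu_p$. Note that the constituents of $W$ are the four summands of
\begin{equation}\label{eq:four}
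\F_p[G/B]=1\oplus\St_1\oplus\St_2\oplus(\St_1\otimes\St_2).
\end{equation}

We use two theorems about $J_0(M)$, valid since $M$ is squarefree and $p\geq5$. Vatsal proved that every subgroup of $J_0(M)$ isomorphic to $\mu_p$ lies in the kernel of $J_0(M)\to J_1(M)$ \cite[Theorem 1.1]{Vatsal}. Ohta proved that the $p$-primary torsion of $J_0(M)(\Q)$ lies in the cuspidal subgroup \cite{Ohta}.

\subsection{Trivial quotients}
Put $V_i=W_i^\vee$ and $V=V_1\otimes V_2$. These are spaces of functions on the relevant coset spaces, since $W$ is a quotient of $\Z_p[G/D]$. The space $V_i^{U_i}$ is a plane of functions on the cyclic group $\F_{N_i}^\times/\{\pm1\}$, on which translations act unipotently. So it is spanned by $1$ and $x_i=\log_i$. Under (H2), the boundary class $x_i\in\HH_c(V)$ induces the functional $\pm\log_i\circ\lambda$ on $\tilde T$.

\begin{proposition}\label{prop:trivialquot}
The space $\Hom_{G_\Q}(\HH(W),\F_p)=\HH_c(V)^{G_\Q}$ is spanned by $x_1$ and $x_2$.
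\end{proposition}

\begin{proof}
We first show that every invariant class in $H^1_c(\overline Y_0(M),\F_p)$ is a boundary class. Otherwise its image in $H^1(\overline X_0(M),\F_p)=\Hom(\mu_p,J_0(M))$ is nonzero. By Vatsal's theorem, this image is the class of the subcover of $X_1(M)\to X_0(M)$ given by a nonzero character $\psi\colon(\Z/M\Z)^\times\to\F_p$. Galois acts trivially on the fibre over one of the cusps $0,\infty$, and by $\pm\psi$ on the fibre over the other. This contradicts Lemma \ref{lem:lifts}. It follows that $\HH_c(R)^{G_\Q}$ is the line $R^U$ for each nontrivial summand $R$ of \eqref{eq:four}.

Let $V'$ be the kernel of $V\to\St_1\otimes\St_2$. There is an exact sequence $0\to1\to V'\to\St_1\oplus\St_2\to0$, so (H1) gives an injection
\begin{equation}\label{eq:old}
\HH_c(V')\hookrightarrow\HH_c(\St_1)\oplus\HH_c(\St_2).
\end{equation}
Let $y\in\HH_c(V)$ be invariant. The function $x_1x_2$ maps to a generator of $(\St_1\otimes\St_2)^U$, so $y=a\,x_1x_2+y'$ with $a\in\F_p$ and $y'\in\HH_c(V')$.

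Choose $g\in I_{N_2}$ with $gx_2=x_2+1$. Then $g$ fixes $x_1$, and $0=(g-1)y=ax_1+(g-1)y'$. Project this equation to $\HH_c(\St_1)=H^1_c(\overline Y_0(N_1),\F_p)$. That module is unramified at $N_2$, and $x_1$ is nonzero in it. Thus $a=0$. By \eqref{eq:old}, the invariants have dimension at most two. They contain the independent classes $x_1$ and $x_2$.
\end{proof}

\subsection{Cyclotomic quotients}
Let $\KK=H^1(\overline Y(M),\mu_p)$ and $\KK_0=\KK^{G_\Q}$. We bound the space of maps $W\to\KK_0$, and then construct all of them from Siegel units.

\begin{lemma}\label{lem:three}
We have $\dim\Hom_{\tilde G}(W,\KK_0)\leq3$.
\end{lemma}

\begin{proof}
By left exactness, it suffices to bound $\Hom_{\tilde G}(R,\KK_0)$ for each summand $R$ of \eqref{eq:four}. These are self-dual. The direct sum of the natural maps
\[
\iota_R\colon\HH(R)\to\Hom_{\tilde G}(R,\KK)
\]
is the pullback $H^1(\overline Y_0(M),\mu_p)\to\KK^{\tilde B}$. By Hochschild--Serre, its kernel and cokernel embed in the groups $H^j(\tilde B\cap\SL_2,\mu_p)=H^j(\Delta,\F_p)(1)$ with $j=1,2$. These groups are odd. So each $\iota_R$ is bijective on even parts. In particular, $R=1$ contributes nothing.

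By the Eichler--Shimura relation, $\m$ kills $\KK_0^{\tilde B}$. By Proposition \ref{prop:levelN}(i), each $R=\St_i$ therefore contributes at most one dimension.

Now let $R=\St_1\otimes\St_2$. The kernel $H^1(\SL_2(\Z/M\Z),R)(1)$ of $\iota_R$ vanishes by the K\"unneth formula. Hence $\Hom_{\tilde G}(R,\KK_0)=\HH(R)^{G_\Q}$. Since $Y_0(M)$ has a $\Q((q))$-point, every invariant class in $H^1(\overline Y_0(M),\mu_p)$ comes from $H^1(Y_0(M),\mu_p)$. The group $\Pic(Y_0(M))$ is the quotient of $J_0(M)(\Q)$ by the finite cuspidal subgroup, so it has no $p$-torsion by Ohta's theorem. Thus every invariant class comes from a unit. There are four cusps, so these classes span at most three dimensions. Each $\HH(\St_i)$ contains one of them, namely the class of $\delta(z)/\delta(N_iz)$. This leaves at most one dimension for $R$.
\end{proof}

\begin{proposition}\label{prop:muquot}
We have $\Hom_{G_\Q}(\HH(W),\mu_p)=0$.
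\end{proposition}

\begin{proof}
\textit{A model for $W_i$.} Let $\tilde W_i$ be the space of $\F_p$-valued functions $\phi$ on the vectors of order $N_i$ in $(\Q/\Z)^2$ such that
\[
\phi(bv)=\phi(v)+\gamma_i(\phi)\log_ib\qquad(b\in\F_{N_i}^\times)
\]
for some scalar $\gamma_i(\phi)$. Modulo constant functions, this is a $G$-module with submodule $\St_i$ and trivial quotient. It does not split, because $\SL_2(\F_{N_i})$ is perfect and transitive on the vectors of order $N_i$. So it is a quotient of $P_i$. The element $\varpi_i$ kills its two distinct constituents, and hence kills it. It is therefore isomorphic to $W_i$.

\textit{Three maps.} For nonzero $v\in(\frac1M\Z/\Z)^2$, let $g_v\in\OO(Y(M))^\times\otimes\Z[1/6M]$ be the Siegel unit \cite[\S1]{Kato}. These units are permuted by $\tilde G$, and they satisfy $\prod_{nv'=v}g_{v'}=g_v$. Up to a root of unity, the leading coefficient of $g_v$ at $\infty$ is $1-e^{2\pi i\beta}$ if $v=(0,\beta)$, and is $1$ otherwise. Put
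\[
\Theta_i(\phi_i)=\prod_{v_i}g_{v_i}^{\phi_i(v_i)},\qquad
\Theta_{12}(\phi_1\otimes\phi_2)=\prod_{v_1,v_2}g_{v_1+v_2}^{\phi_1(v_1)\phi_2(v_2)}
\]
modulo $p$-th powers, where $v_i$ runs over the vectors of order $N_i$.

The unit $\prod g_{v_i}$ is $\tilde G$-invariant, hence constant. The distribution relation gives
\[
\Theta_{12}(1\otimes\phi_2)=\prod_{v_2}(g_{N_1v_2}/g_{v_2})^{\phi_2(v_2)}=\Theta_2(1)^{-\gamma_2(\phi_2)\log_2N_1},
\]
which is constant as well. The same holds with the indices exchanged. Constants vanish in $\KK$. Taking Kummer classes, we obtain three elements $\Theta_1\otimes\gamma_2$, $\gamma_1\otimes\Theta_2$ and $\Theta_{12}$ of $\Hom_{\tilde G}(W,\KK_0)$.

\textit{Values at the cusps.} Choose $\phi_i$ with $\gamma_i(\phi_i)=1$. A linear combination of the three maps sends $\phi_1\otimes\phi_2$ to the class of
\[
h=\Theta_1(\phi_1)^{a_1}\,\Theta_2(\phi_2)^{a_2}\,\Theta_{12}(\phi_1\otimes\phi_2)^{a}.
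\]
We claim that if this class lifts to an invariant element of $H^1_c(\overline Y(M),\mu_p)$, then $a_1=a_2=a=0$.

The curve $Y(M)$ is geometrically connected over $L=\Q(\mu_M)$, and its cusps are $L$-rational. If an invariant lift exists, then the divisor of $h$ is divisible by $p$. By Lemma \ref{lem:lifts}, the leading coefficients of $h$ at all cusps then agree in $L^\times/L^{\times p}$.

Write $e^{2\pi i/M}=\zeta_1\zeta_2$ with $\zeta_i$ of order $N_i$. Every vector $w=w_1+w_2$ of order $M$ is moved to $(0,1/M)$ by an element of $\SL_2(\Z)$, and so determines a cusp. Set $t_i=\phi_i(w_i)$. The pair $(t_1,t_2)$ takes all values in $\F_p^2$ as $w$ varies. At this cusp, the leading coefficients of $\Theta_i(\phi_i)$ and $\Theta_{12}(\phi_1\otimes\phi_2)$ are
\[
\prod_{b_i}(1-\zeta_i^{b_i})^{t_i+\log_ib_i}\quad\text{and}\quad
\prod_{b_1,b_2}(1-\zeta_1^{b_1}\zeta_2^{b_2})^{(t_1+\log_1b_1)(t_2+\log_2b_2)},
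\]
where $b_i$ runs over $\F_{N_i}^\times$. The norm of $1-\zeta_i$ is $N_i$, and the norm of $1-\zeta_1\zeta_2$ is $1$. Moreover
\[
\prod_{b_1,b_2}(1-\zeta_1^{b_1}\zeta_2^{b_2})^{\log_2b_2}
=\prod_{b_2}\Bigl(\frac{1-\zeta_2^{N_1b_2}}{1-\zeta_2^{b_2}}\Bigr)^{\log_2b_2}=N_2^{-\log_2N_1},
\]
and symmetrically. Up to a factor independent of $w$, the leading coefficient of $h$ is thus
\[
\bigl(N_1^{a_1}N_2^{-a\log_2N_1}\bigr)^{t_1}\bigl(N_2^{a_2}N_1^{-a\log_1N_2}\bigr)^{t_2}.
\]
Since $L/\Q$ is abelian and $p$ is odd, $N_1$ and $N_2$ are independent in $L^\times/L^{\times p}$. As $\log_2N_1\neq0$, the claim follows.

\textit{Conclusion.} The zero class has an invariant lift, so the claim shows that our three maps are independent. By Lemma \ref{lem:three}, they form a basis. By (H2), an element of $\Hom_{G_\Q}(\HH(W),\mu_p)$ is a $\tilde G$-map $y\colon W\to H^1_c(\overline Y(M),\mu_p)^{G_\Q}$. The claim shows that its composite with the map to $\KK$ is zero. So $y$ takes values in the boundary classes. Inertia at $p$ acts on these as it does on $\mu_p$, and hence $y=0$.
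\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\begin{theorem}\label{thm:two}
Let $f$ be an Eisenstein newform on $\Gamma_0(M^2)$. Every rational divisor $Z$ on $X$ of degree prime to $p$ has nonzero $f$-component.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:reduction}(i), the Hecke operators give a projection $\tilde T\otimes\OO\to V_f$ whose image is a stable lattice $\Lambda$. By Proposition \ref{prop:reduction}(ii), $\bar\Lambda=\Lambda/\pp\Lambda$ is a quotient of $\HH(W)\otimes k$. By Proposition \ref{prop:muquot}, it has no quotient $k(1)$. There is thus a nonsplit exact sequence
\[
0\to k(1)\to\bar\Lambda\to k\to0.
\]
In particular $\bar\Lambda^{G_\Q}=0$, so $H^1(\Q,\Lambda)$ is torsion free.

By Proposition \ref{prop:trivialquot}, the composite $\tilde T\to\bar\Lambda\to k$ equals $\psi\circ\lambda$ for a nonzero homomorphism $\psi\colon\Delta\to k$. By Lemma \ref{lem:degree}, the image of $\kappa(Z)$ in $H^1(\Q,k)$ is $\pm(\deg Z)\psi$, which is nonzero. So the image of $\kappa(Z)$ in $H^1(\Q,\Lambda)$ is nonzero, and therefore not torsion. Since $\kappa$ is Hecke equivariant, the theorem follows.
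\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $E$ as in Lemma \ref{lem:field}. The statement about analytic ranks follows from Theorem \ref{thm:two} for $Z_E$ and Proposition \ref{prop:GZ}.

The lower bound follows from the counting formulas of \cite{LPW}; here is a direct argument. Let $\chi_i$ be a nontrivial character of $\Delta_i$, and let $\mathcal L$ be a stable $\OO$-lattice in $\pi(\chi_1)\otimes\pi(\chi_2)$. Its reduction has the constituents \eqref{eq:four}. For a finite module $R$ with such constituents, $H^0(\overline{\mathcal Y},R(1))$ is odd. So $\HH(-)^+$ is exact on these modules, and $\HH(\mathcal L)^+_\m$ is $\OO$-free of rank
\[
\dim H^1(\overline Y_0(M),\mu_p)^+_\m\geq3+2+2.
\]
Here the cusps contribute $3$. Each level $N_i$ contributes two oldform copies of an Eisenstein newform, by Theorem \ref{thm:mazur}.

The noncuspidal part of $\HH(\mathcal L)$ has rank at most that of $\mathcal L^U$, which is $4$. Hence at least three Eisenstein newforms have types $\pi(\chi_1)$ and $\pi(\chi_2)$, and these forms have level $M^2$. There are at least $(p-1)^2/4$ such pairs of types.
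\end{proof}

\end{document}
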